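\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[equation]{Remarks}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathbb O}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Hom}{Hom}
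\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Vector bundles, Bessel periods and moments of $L$-functions\\ over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a curve of genus at least two over $\F_q$, we study the everywhere unramified cusp forms on $\GL_n$ with a fixed central character, as $n\to\infty$. We find their asymptotic number. We then prove the conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for all moments of their $L$-functions, with a power saving. With harmonic weights this holds for every $q$. Without weights it holds for $q\ge10^9$, a bound independent of the order of the moment, and for the remaining $q$ after an exponentially small proportion of the forms is discarded. The proof rests on an exact orthogonality relation for Bessel periods, which comes from the Harder--Narasimhan filtration.
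\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Main results}

\subsection{Cusp forms of large rank}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over $\F_q$. Both $X$ and $q$ stay fixed; the parameter that grows is a rank $n$. Let $\Omega$ be the canonical bundle, $h=\#\Pic^0X$, and $\zeta(t)=\sum_{D\ge0}t^{\deg D}$. We put
\[
Z(t)=\zeta(t/q),\qquad \kappa=\lim_{t\to1}(1-t)Z(t)=\frac{hq^{1-g}}{q-1},\qquad \beta=\prod_{l\ge2}\zeta(q^{-l}),\qquad N=(2g-2)n .
\]

Let $\cF_n$ be the set of everywhere unramified unitary cuspidal representations of $\GL_n$ over the function field of $X$. By L.~Lafforgue \cite{La}, the Satake parameter $A_x$ of $\pi\in\cF_n$ at a closed point $x$ is a conjugacy class in $U(n)$. The central character $\xi_\pi(D)=\prod_x(\det A_x)^{D(x)}$ is a unitary character of $\Pic X$. The set $\cF_n(\xi)=\{\pi\mid\xi_\pi=\xi\}$ is finite. For $\xi$ of finite order it may be identified with the set of irreducible $\ell$-adic local systems of rank $n$ and determinant $\xi$ on $X$.

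Throughout, implied constants and the positive constants $c,C$ may depend on $X$ and on the order $r$ of the moment under consideration, but not on $n$ or $\xi$.

\begin{thm}\label{count}
One has $\ \#\cF_n(\xi)=n\,\beta\,q^{(g-1)(n^2-1)}\big(1+O(q^{-cn})\big)$.
\end{thm}

\subsection{Moments}
We normalize the standard $L$-function by
\[
L(\pi,z)=\prod_x\det\big(1-(z/\sqrt q)^{\deg x}A_x\big)^{-1},
\]
so that the critical line is $|z|=1$ and the central point is $z=1$. For $n\ge2$ this is a polynomial of degree $N$ with all zeros on the unit circle; the conductor is $q^N$. On that circle one has $L(\pi,z)=\varepsilon z^N\overline{L(\pi,z)}$, where $\varepsilon=\xi_\pi(\Omega)$. Thus moments of $|L|^2$ are a special case of moments of $L$.

Fix $r\ge0$. For a function $Y$ with a simple pole at $1$, put
\begin{equation}\label{recipe}
R_Y(z_1,\dots,z_r)=\sum_{S\subset\{1,\dots,r\}}\ \prod_{j\notin S}\varepsilon z_j^N\prod_{i\in S,\ j\notin S}Y(z_i/z_j).
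\end{equation}
This sum is symmetric, so its poles along $z_i=z_j$ cancel. The recipe of \cite{CFKRS} predicts that the mean of $\prod_iL(\pi,z_i)$ over $\cF_n(\xi)$ is $R_{Z_\infty}$, where
\[
Z_\infty(t)=\prod_{l\ge1}\zeta(q^{-l}t)
\]
comes from the large rank limit of the local Plancherel measures. Our main result confirms this.

\begin{thm}\label{main}
For every $r\ge1$ there is $c>0$ such that the following hold, uniformly for $|z_1|=\dots=|z_r|=1$.

{\rm(i)} If $q\ge10^9$, then
\[
\frac1{\#\cF_n(\xi)}\sum_{\pi\in\cF_n(\xi)}\ \prod_{i=1}^rL(\pi,z_i)=R_{Z_\infty}(z_1,\dots,z_r)+O(q^{-cn}).
\]

{\rm(ii)} For any $q$, let $\cF_n^\flat(\xi)$ consist of the $\pi\in\cF_n(\xi)$ with $\max_{|z|=1}|L(\pi,z)|^r\le q^{cn}$. This subset omits a proportion $O(q^{-cn})$ of $\cF_n(\xi)$, and the formula of {\rm(i)} holds for it.
\end{thm}

In particular, we obtain the asymptotics predicted by Keating and Snaith \cite{KS}.

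\begin{cor}\label{ks}
Let $q\ge10^9$. For every integer $k\ge1$, as $n\to\infty$,
\[
\frac1{\#\cF_n(\xi)}\sum_{\pi\in\cF_n(\xi)}|L(\pi,1)|^{2k}\ \sim\ (\kappa\beta N)^{k^2}\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}.
\]
\end{cor}

\subsection{Harmonic weights}
Write the Rankin--Selberg $L$-function of $\pi$ as
\[
\cL_\pi(u)=\prod_x\det\big(1-(u/q)^{\deg x}A_x\otimes\bar A_x\big)^{-1},
\]
and put $L^*_\pi=\lim_{u\to1}(1-u)\cL_\pi(u)$. Thus $L_\pi^*/\kappa$ is the adjoint $L$-value at the edge of the critical strip. The harmonic weight of $\pi$ is
\[
w_\pi=\frac{\kappa\,q^{-(g-1)(n^2-1)}}{n\,L^*_\pi}.
\]
With these weights the function $Z_\infty$ in the prediction becomes $Z$. No restriction on $q$ is needed, and we save essentially the square root of the conductor.

\begin{thm}\label{harm}
For any $q$ and any $r\ge0$, uniformly for $|z_i|=1$,
\[
\sum_{\pi\in\cF_n(\xi)}w_\pi\prod_{i=1}^rL(\pi,z_i)=R_Z(z_1,\dots,z_r)+O\big(n^Cq^{-N/2}\big).
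\]
\end{thm}

\begin{rems}
(i) We expect Theorem \ref{main}(i) to hold for all $q$, but do not prove this. The bound $10^9$ is used only in Section \ref{app}, and has not been optimized.

(ii) The degree of the Euler product grows with the conductor. Our results do not apply to families of fixed degree.
\end{rems}

\subsection{Bessel periods}
Unramified automorphic forms are functions on vector bundles. Let $\mathcal D_n$ be the space of finite linear combinations of isomorphism classes $[E]$ of bundles of rank $n$. We regard its elements as functionals on automorphic forms, and give it the Hermitian form $([E],[E'])=\#\Iso(E,E')$.

Put $L_a=\Omega^{-a}$ and $m=n-r$. Given a bundle $F$ of rank $r$, consider the filtered bundles with successive quotients $F\oplus L_1,L_2,\dots,L_m$. Their average against an additive character of the groups $\Ext^1(L_{a+1},L_a)=\F_q$, normalized as in \S\ref{chains}, is the \emph{Bessel period} $B_F\in\mathcal D_n$.

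\begin{thm}\label{orth}
If $n>2r$ then, for any bundles $F,F'$ of rank $r$,
\[
(B_F,B_{F'})=(q-1)\cdot\#\Iso(F,F')\cdot\#\Hom(L_1,F)\cdot\#\Hom(F,L_m).
\]
\end{thm}

The last two factors equal $1$ when the slopes of $F$ lie strictly between $\deg L_m$ and $\deg L_1$, an interval of length about $N$. So the $B_F$ behave like the Schur functions on $U(N)$ attached to partitions with at most $r$ columns.

The theorem is used as follows. The sum of the $B_F$ against an Eisenstein series on $\GL_r$ represents $\prod_iL(\pi,z_i)$, and the theorem bounds its norm. We pair this sum with a Whittaker period. The pairing can be computed exactly, and it gives \eqref{recipe}. The Whittaker period turns out to be exponentially close to the cuspidal subspace, so only cusp forms matter. This last step, and the removal of the weights, depend on counting indecomposable bundles.

\subsection{Relation to earlier works}
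The conjectures of \cite{KS}, \cite{CFKRS} were carried over to function fields by Andrade and Keating \cite{AK}. In the limit $q\to\infty$, moments are governed by the equidistribution theory of Katz and Sarnak \cite{KaS}. For fixed $q$, analytic methods reach low moments; see e.g.\ \cite{Fl}. A cohomological approach to higher moments was proposed by Sawin \cite{Sa}. The closest result to ours is due to Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}. It establishes the $r$-th moment of quadratic Dirichlet $L$-functions for $q$ large in terms of $r$. We know of no family in the literature for which all moments have been obtained with one and the same $q$.

For fixed rank, moments of Rankin--Selberg $L$-functions have been studied by means of periods in \cite{DGG}, \cite{Bl}, \cite{JN}, \cite{DJN}. Beineke and Bump \cite{BB} observed that the terms of the recipe match those of a constant term of an Eisenstein series on $\GL_{2k}$; in \S\ref{harmpf} this match becomes a step in a proof. The analogy with Schur functions refers to the computation of random matrix moments by Bump and Gamburd \cite{BG}. Lemma \ref{exch} is an unramified form of the root exchange lemma of \cite[Lemma 7.1]{GRS}. Approximating harmonic weights by a short Dirichlet polynomial is a device of Kowalski and Michel \cite{KM}.

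The number of unramified cusp forms was computed by Drinfeld \cite{Dr} for $n=2$. Yu \cite{Yu} expressed it for all $n$ through numbers of indecomposable bundles, and found its behaviour under extension of $\F_q$. Theorem \ref{count} concerns a different limit, and its proof does not use the trace formula.

\subsection{Layout of the paper}
Section \ref{s2} develops a calculus of unipotent periods. In Section \ref{s3} we prove Theorem \ref{orth} and compute the pairing of Bessel and Whittaker periods. Section \ref{s4} bounds the continuous spectrum. Section \ref{s5} contains a twisted form of Theorem \ref{harm}. In Section \ref{s6} we remove the weights, using for Theorem \ref{main}(i) a large deviation estimate proved in Section \ref{app}.

\section{Unipotent periods}\label{s2}

\subsection{}
Let $K$ be the function field of $X$, with adeles $\A$ and integral adeles $\OO$. Fix a nontrivial character $\psi$ of $\F_q$. We write $\chi$ for the Euler characteristic. By the \emph{slopes} of a bundle we mean its Harder--Narasimhan (HN) slopes.

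Let $E$ be a bundle, and let $\fn\subset\mathcal End\,E$ be a subbundle which is a nilpotent algebra under composition. Put $U=1+\fn_K$ and $[U]=U(K)\backslash U(\A)$. We normalize measures by $\vol[U]=1$, so that $\vol U(\OO)=q^{\chi(\fn)}$. For $u\in U(\A)$, let $uE$ be the bundle with generic fibre $E_K$ and lattices $u_xE_x$. A map $\theta:\fn\to\Omega$ that kills $\fn^2$ gives a character
\[
\psi_\theta(1+y)=\psi\Big(\sum_x\operatorname{Tr}\operatorname{Res}_x\theta(y)\Big)
\]
of $U(\A)$, trivial on $U(K)$ and on $U(\OO)$. We define
\[
\langle E,\fn,\theta\rangle=q^{-\chi(\fn)/2}\int_{[U]}\psi_\theta(u)\,[uE]\,du\ \in\ \mathcal D_n .
\]

\begin{lem}\label{four}
Let $\fn'\supset\fn\supset\fn'^2$, and let $\theta:\fn'\to\Omega$ kill $\fn'^2$. Then
\[
\langle E,\fn,\theta\rangle=q^{\chi(\fn'/\fn)/2}\sum_{\eta\in\Hom(\fn'/\fn,\,\Omega)}\langle E,\fn',\theta+\eta\rangle .
\]
\end{lem}

\begin{proof}
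The function $u'\mapsto\int_{[U]}\psi_\theta(uu')[uu'E]\,du$ on $U'(\A)$ factors through the finite group $H^1(X,\fn'/\fn)$. The dual of this group is $\Hom(\fn'/\fn,\Omega)$. Apply Fourier inversion at $u'=1$.
\end{proof}

\begin{lem}\label{exch}
Let $\fa,\fb$ and $\fd=\fa+\fb$ be algebras as above, with $\fc=\fa\cap\fb\supset\fd^2$. Suppose that $\theta:\fd\to\Omega$ kills $\fa^2$ and $\fb^2$, and that $\theta(yy'-y'y)$ induces a perfect pairing $\fa/\fc\times\fb/\fc\to\Omega$. Then $\langle E,\fa,\theta\rangle=\langle E,\fb,\theta\rangle$.
\end{lem}

\begin{proof}
Let $A,B,C$ be the groups of $\fa,\fb,\fc$. Since $\theta$ kills $\fc\fd$ and $\fd\fc$, conjugation by $A$ and $B$ preserves $\psi_\theta$ on $C(\A)$. Moreover, $\psi_\theta(aba^{-1}b^{-1})$ is the bicharacter defined by the pairing. So $(A/C)(K)$ is the dual group of $[B/C]$.

Put $f(a)=\int_{[B]}\psi_\theta(b)[baE]\,db$. Fourier expansion along $[B/C]$ gives
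\[
\int_{[C]}\psi_\theta(c)[caE]\,dc=\sum_{\gamma\in(A/C)(K)}f(\gamma a),
\quad\text{whence}\quad
\int_{[A]}\psi_\theta(a)[aE]\,da=\int_{(A/C)(\A)}\psi_\theta(a)f(a)\,da .
\]
For $b\in B(\OO)$ we have $bE=E$, so $f(a)=\psi_\theta(aba^{-1}b^{-1})^{-1}f(a)$. Hence the last integrand is supported on $(A/C)(\OO)$, where it equals $f(1)$. That group has volume $q^{\chi(\fa/\fc)}$. It remains to note that $\chi(\fa/\fc)=-\chi(\fb/\fc)$, by Serre duality.
\end{proof}

\subsection{Chains}\label{chains}
A \emph{chain} $\bG$ is a sequence of bundles $G_1,\dots,G_m$ with maps $\theta_a:G_a\to G_{a+1}\otimes\Omega$. Put $E=\bigoplus G_a$ and $\fu=\bigoplus_{a<b}\cHom(G_b,G_a)$. Via the trace, the $\theta_a$ define a map $\theta:\fu\to\Omega$. We set
\[
W(\bG)=\langle E,\fu,\theta\rangle .
\]
This depends only on the isomorphism class of $\bG$. In particular, it does not change when $\psi$ is replaced by $\bar\psi$. Each bundle $uE$ carries a filtration with quotients $G_a$.

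The Bessel period is $B_F=W(F\oplus L_1,L_2,\dots,L_m)$, where the maps are the identifications $L_a=L_{a+1}\otimes\Omega$, extended by zero on $F$.

\begin{lem}\label{pair}
Let $\bG,\bG'$ be chains of length $m$ with $\rk G_a=\rk G'_a>0$. Assume one of the following.

{\rm(a)} All isomorphisms $uE\to u'E'$ respect the filtrations.

{\rm(b)} The terms with $1<a<m$ are line bundles, all maps $\theta_a,\theta'_a$ are nonzero, and for some $1\le a<m$ all isomorphisms $uE\to u'E'$ respect the $a$-th step.

Then $(W(\bG),W(\bG'))=\#\Iso(\bG,\bG')$.
\end{lem}

\begin{proof}
Identify both generic fibres with one space $V$, with flag $V_\bullet$. The inner product equals
\[
q^{-(\chi(\fu)+\chi(\fu'))/2}\sum_{\gamma\in\GL(V)}\int_{[U]}\int_{[U]}\psi_\theta(u)\overline{\psi_{\theta'}(u')}\;\mathbf 1(\gamma uE=u'E')\,du\,du'.
\]
Unfolding shows, as usual, that a double coset $U(K)\gamma U(K)$ contributes zero unless
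\[
\psi_\theta(v)=\psi_{\theta'}(\gamma v\gamma^{-1})\quad\text{for all }v\in(U\cap\gamma^{-1}U\gamma)(\A).
\]
Suppose we are in case (b), this condition holds, and $\gamma V_a=V_a$. Then $U\cap\gamma^{-1}U\gamma$ contains $1+\Hom(V/V_a,V_a)$. On this group each character is given by a map $V_a\to(V/V_a)\otimes\Omega$. The map has kernel $V_{a-1}$ if $a>1$, and image $(V_{a+1}/V_a)\otimes\Omega$ if $a+1<m$. So $\gamma$ preserves $V_{a\pm1}$, and by induction it preserves the flag.

In both cases we are left with the cosets $\gamma U(K)$, with $\gamma$ block diagonal. Such a coset contributes only if $\gamma$ induces isomorphisms $G_a\to G_a'$. Unfolding the integral over $u$, its contribution is then
\[
q^{-\chi(\fu)}\vol U(\OO)\int_{[U]}\psi_\theta(\gamma^{-1}u'\gamma)\overline{\psi_{\theta'}(u')}\,du'.
\]
This is $1$ if $\gamma$ intertwines $\theta$ and $\theta'$, and $0$ otherwise.
\end{proof}

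\subsection{Whittaker periods}
Let $D=(D_1\ge\dots\ge D_n)$ be a sequence of divisors. The line bundles $L_{a-r}(-D_a)$, $1\le a\le n$, form a chain under the natural inclusions. Let $W_D$ be its period. Shintani's formula \cite{Shi} says that
\begin{equation}\label{shin}
W_D(\phi)=s_D\cdot W_0(\phi),\qquad s_D=\prod_xs_{D(x)}(A_x),
\end{equation}
for any Hecke eigenfunction $\phi$ with Satake parameters $A_x$. Here $s_{D(x)}$ is the character of $\GL_n$ with highest weight $(D_1(x),\dots,D_n(x))$. In our convention, the function $M\mapsto z^{-\deg M}$ on $\Pic X$ has $A_x=z^{\deg x}$.

\begin{lem}\label{kuz}
Let $\deg(D_1-D_n)<(g-1)(n-1)$. Then $(W_D,W_0)=q-1$ if the $D_a$ are all equal to one principal divisor, and $(W_D,W_0)=0$ otherwise.
\end{lem}

\begin{proof}
Call $a\in\{1,\dots,n-1\}$ a \emph{break} if each of the first $a$ line bundles of the chain has larger degree than each of the others. At a break, the $a$-th step of $uE$ belongs to the HN filtration. Every index is a break for $W_0$.

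An index that is not a break for $W_D$ lies in an interval $[i,j)$ with $\deg(D_i-D_j)\ge(2g-2)(j-i)$. A minimal cover by such intervals has multiplicity at most two. Its total length is therefore at most $\deg(D_1-D_n)/(g-1)<n-1$. So a break exists, and Lemma \ref{pair}(b) applies.
\end{proof}

\section{Bessel periods}\label{s3}

\subsection{Moving $F$ along the chain}
Let $\bL$ be the chain $L_1,\dots,L_m$. Let
\[
0=F_{\le0}\subset F_{\le1}\subset\dots\subset F_{\le m}=F
\]
be a filtration by subbundles, with quotients $F_a$, possibly zero. We call it \emph{sparse} if $\Ext^1(F_b,F_a)=0$ whenever $b\ge a+2$.

Let $\fv$, resp.\ $\fv'$, be the algebra of endomorphisms of $F$ that lower the filtration by $1$, resp.\ by $2$. For a sparse filtration $H^1(\fv')=0$. Hence the filtered bundle $F$ is determined by its class
\[
e_F\in H^1(\fv/\fv')=\bigoplus_a\Ext^1(F_{a+1},F_a).
\]
An element $\eta$ of the dual space makes $(F_a)$ into a chain $\bF_\eta$.

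\begin{prop}\label{move}
For any sparse filtration,
\[
B_F=q^{\chi(\fv)/2}\sum_\eta\psi(-\langle\eta,e_F\rangle)\,W(\bF_\eta\oplus\bL).
\]
\end{prop}

\begin{proof}
Put $E=F\oplus L_1\oplus\dots\oplus L_m$. For an endomorphism $y$, let $\theta(y)\in\Omega$ be the sum of its components $L_{a+1}\to L_a$. Given $1\le s\le m$, filter $E$ by assigning level $a$ to $L_a$ and level $\min(a,s)$ to $F_a$. Let $\fn_s$ consist of the endomorphisms that lower the level and whose block $F\to F$ lowers it by at least $2$. Then $B_F=\langle E,\fn_1,\theta\rangle$.

To pass from $s$ to $s+1$, give $Q=F/F_{\le s}$ the level $s+\frac12$ instead. Let $\fd$ consist of the endomorphisms that lower the level and whose block $F\to F$ lowers it by more than $1$. Let $\fc$ consist of the elements of $\fd$ that lower the level by at least $1$. Then
\[
\fd^2\subset\fc,\qquad \fd/\fc=\cHom(L_{s+1},Q)\oplus\cHom(Q,L_s).
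\]
Let $\fa$ and $\fb$ be the preimages of the two summands. For $y,y'\in\fd$, the value $\theta(yy')$ is the composite $L_{s+1}\to Q\to L_s$ of components of $y'$ and $y$. So Lemma \ref{exch} applies.

Now $\fb=\fn_{s+1}$. Also $\fa\supset\fn_s\supset\fa^2$, and $\fa/\fn_s=\cHom(Q,F_{s-1})$ has no $H^1$. Lemma \ref{four} therefore gives
\[
\langle E,\fn_s,\theta\rangle=q^{\chi(\cHom(Q,F_{s-1}))/2}\,\langle E,\fn_{s+1},\theta\rangle .
\]
Multiplying over $s$, we get $B_F=q^{\chi(\fv')/2}\langle E,\fn_m,\theta\rangle$.

Finally, $\fn_m$ lies in the full nilradical $\fu$ of the filtration with quotients $F_a\oplus L_a$, and $\fu/\fn_m=\fv/\fv'$. Apply Lemma \ref{four} once more. Passing from $F$ to $\bigoplus F_a$ is a translation by an element of $1+\fv(\A)$ of class $e_F$, and this produces the factor $\psi(-\langle\eta,e_F\rangle)$.
\end{proof}

\subsection{Proof of Theorem \ref{orth}}\label{orthpf}
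For $1\le a<m$, let $F_{\le a}$ be the step of the HN filtration with slopes $>\deg L_a-(g-1)$. If $b\ge a+2$, the slopes of $F_a$ exceed those of $F_b$ by more than $2g-2$. So this filtration is sparse, by Serre duality. Filter $F'$ in the same way.

The slopes of the bundles $F_a\oplus L_a$ lie in disjoint decreasing intervals that do not depend on $F$. So the bundles in Proposition \ref{move} are filtered by steps of their HN filtrations. If $\rk F_a\ne\rk F'_a$ for some $a$, both sides of the theorem vanish. Otherwise Lemma \ref{pair}(a) applies.

We count isomorphisms of chains. We have $\End\bL=\F_q$. Since $r<m$, some $F_a$ is zero, so every composite $\bL\to\bF_\eta\to\bL$ vanishes. Hence an isomorphism $\bF_\eta\oplus\bL\to\bF'_{\eta'}\oplus\bL$ has a nonzero block $\bL\to\bL$. Taking Schur complements, the number of isomorphisms is
\[
(q-1)\cdot\#\Iso(\bF_\eta,\bF'_{\eta'})\cdot\#\Hom(\bL,\bF'_{\eta'})\cdot\#\Hom(\bF_\eta,\bL).
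\]
Here $\Hom(\bL,\bF'_{\eta'})=\Hom(L_1,F_1')=\Hom(L_1,F')$, and dually $\Hom(\bF_\eta,\bL)=\Hom(F,L_m)$.

Next, let $I$ be the set of graded isomorphisms $\bigoplus F_a\to\bigoplus F'_a$ that take $e_F$ to $e_{F'}$. Orthogonality of characters gives
\[
\sum_{\eta,\eta'}\psi\big(\langle\eta',e_{F'}\rangle-\langle\eta,e_F\rangle\big)\,\#\Iso(\bF_\eta,\bF'_{\eta'})=q^{h^1(\fv)}\,\#I .
\]
The set $I$ consists of the graded isomorphisms that lift to $F\to F'$, and each has $q^{h^0(\fv)}$ lifts. Thus $q^{\chi(\fv)+h^1(\fv)}\#I=\#\Iso(F,F')$, which proves the theorem. \qed

\medskip
Call $F$ \emph{bounded} if its slopes lie between $\deg L_{m+r}$ and $\deg L_{1-r}$. For such $F$ the last two factors in Theorem \ref{orth} are $O(1)$.

A cusp form vanishes on any bundle with two consecutive slopes more than $2g-2$ apart, since the corresponding extension group is zero. The bundles in Proposition \ref{move}, for the filtration just used, have the slopes of $F\oplus\bigoplus L_a$. It follows that
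\begin{equation}\label{supp}
B_F(\phi)=0\quad\text{if $\phi$ is cuspidal and $F$ is not bounded.}
\end{equation}

\subsection{Pairing with a Whittaker period}
By a \emph{partition} we mean a finite sequence $\la=(\la_1\ge\la_2\ge\dots)$ of nonzero effective divisors. We put $|\la|=\sum\deg\la_i$. For $|\la|+|\nu|\le n$, let
\[
[\la,\nu]=(\la_1,\la_2,\dots,0,\dots,0,\dots,-\nu_2,-\nu_1).
\]
For $M\in\Pic X$, let $W_{M,\la,\nu}$ be the period of the chain of $W_{[\la,\nu]}$ tensored with $M^{-1}$. By \eqref{shin},
\[
W_{M,\la,\nu}(\phi)=\xi_\pi(M)\,s_{[\la,\nu]}\,W_0(\phi).
\]
The constant term of a function $\sigma$ on bundles of rank $r$ is
\[
\CT\sigma(A',A'')=\langle A'\oplus A'',\cHom(A'',A'),0\rangle(\sigma).
\]

\begin{prop}\label{bw}
Let $n$ be large in terms of $r$, and $|\la|+|\nu|\le n/20$. Then $(B_F,W_{M,\la,\nu})=0$ unless $F$ is bounded and there is a decomposition $r=r'+r''$ such that $M\cong\Omega^{r''}$, $\la$ has at most $r'$ terms, and $\nu$ has at most $r''$ terms.

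For such $M,\la,\nu$, let $\bA'$ and $\bA''$ be the first $r'$ and the last $r''$ terms of the chain of $W_{M,\la,\nu}$. Then
\[
\sum_F\frac{\sigma(F)\,(B_F,W_{M,\la,\nu})}{\#\Aut F}
=(q-1)\,q^{\frac12((g-1)(r'^2+r''^2)-|\la|-|\nu|)}\,\big(W(\bA')\otimes W(\bA'')\big)(\CT\sigma).
\]
\end{prop}

\begin{proof}
Since $F$ has at most $r$ slopes, there is $a\in(n/3,2n/3)$ such that none of them lies between $\deg L_{a+2}$ and $\deg L_{a-1}$. Then $F=F'\oplus F''$, where $F'$ has the higher slopes and $F''$ the lower ones. Let $r',r''$ be their ranks. The filtration with $F_1=F'$ and $F_m=F''$ is sparse. Proposition \ref{move} gives
\[
B_F=q^{\chi_0/2}\,W(\bG),\qquad \bG=(F'\oplus L_1,L_2,\dots,L_{m-1},L_m\oplus F''),\qquad \chi_0=\chi(\cHom(F'',F')).
\]
In the bundles occurring in $W(\bG)$, the $a$-th step is an HN step, of rank $r'+a$.

Now group together the first $r'+1$, and also the last $r''+1$, line bundles in the chain of $W_{M,\la,\nu}$. This writes $W_{M,\la,\nu}$ as an average of periods $W(\bG')$, where $G_1'$ and $G'_m$ run over iterated extensions of the grouped line bundles. The bound on $|\la|+|\nu|$ makes $r'+a$ a break. So Lemma \ref{pair}(b) applies to $\bG$ and $\bG'$.

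An isomorphism $\bG\to\bG'$ can exist only if the line bundles in positions $r'+1,\dots,r'+m$ form a chain isomorphic to $\bL$. This gives the conditions on $M,\la,\nu$. In that case we have extensions
\[
0\to A'\to G'_1\to L_1\to0,\qquad 0\to L_m\to G'_m\to A''\to0,
\]
where $A',A''$ are iterated extensions of the terms of $\bA',\bA''$. An isomorphism of chains consists of a nonzero scalar, splittings of these two sequences, and isomorphisms $F'\to A'$, $F''\to A''$. In particular $F$ is bounded. Conversely, if $F=A'\oplus A''$, then $F'=A'$ and $F''=A''$ for any allowed choice of $a$.

For fixed $A'$, only the split extension contributes to the average over $\Ext^1(L_1,A')$. It contributes $q^{\chi_1}$, where
\[
\chi_1=\chi(\cHom(L_1,A'))=(g-1)r'^2-|\la|.
\]
The normalization of $W_{M,\la,\nu}$ turns this into $q^{\chi_1/2}$. The other end gives $q^{\chi_2/2}$, with $\chi_2=(g-1)r''^2-|\nu|$. The remaining averages, over $A'$ and $A''$, are $W(\bA')$ and $W(\bA'')$. To conclude, use
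\[
\#\Aut F=q^{\chi_0}\cdot\#\Aut F'\cdot\#\Aut F'',\qquad \CT\sigma(F',F'')=q^{-\chi_0/2}\sigma(F).\qedhere
\]
\end{proof}

\section{Indecomposable bundles and the continuous spectrum}\label{s4}

\subsection{Spectral decomposition}\label{spec}
We recall some standard results in our normalization. Twisting by the characters $z^{\deg}$, $|z|=1$, makes $\cF_n$ a finite union of circles. Let $d\pi$ be the measure given locally by the probability Haar measure in $z$. Thus a circle whose points have stabilizer of order $\tau$ has volume $1/\tau$. For an eigenform $\phi$, let $\|\phi\|^2$ be the mean over $d$ of $\sum_{\deg E=d}|\phi(E)|^2/\#\Aut E$.

Let $\pi_i\in\cF_{n_i}$, with $n_1+\dots+n_\ell=n$. Let $\cL(u)$ be defined like $\cL_\pi(u)$, from the direct sums of the Satake parameters. We use the description of the poles of Rankin--Selberg $L$-functions \cite{JS}, their functional equation, and the Riemann hypothesis \cite[Th\'eor\`eme VI.10]{La}. They give
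\begin{equation}\label{rh}
\cL(u)=\Theta(u)/\Delta(u),
\end{equation}
where $\Delta$ is a polynomial of degree at most $n^2$ with roots on the unit circle, and $\Theta$ has at most $3gn^2$ zeros and poles, all of modulus at least $\sqrt q$. We normalize by $\Delta(0)=1$. For $\ell=1$ one has $\Delta=1-u^\tau$.

The Rankin--Selberg formula for the norm reads
\begin{equation}\label{norm}
\|\phi\|^2=q^{(g-1)n^2}L^*_\pi\,|W_0(\phi)|^2 .
\end{equation}
To check the constant, let $E_0=\bigoplus_aL_{a-r}$. Unfolding \cite{JS} gives
\[
\sum_{\deg E=\deg E_0-d}\frac{|\phi(E)|^2}{\#\Aut E}\big(\#\Hom(E,L_{n-r})-1\big)=\sum_{D_n\ge0,\ \sum\deg D_a=d}|W_D(\phi)|^2 .
\]
For large $d$ the Hom group has order $q^{d-(g-1)n^2}$ on the support of $\phi$. The right side is $q^d|W_0(\phi)|^2$ times the $d$-th coefficient of $\cL_\pi$. Averaging over $d$ gives \eqref{norm}.

Eisenstein series are defined, by analytic continuation, from
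\[
\Eis(\phi_1,\dots,\phi_\ell)(E)=\sum q^{\chi(\fu)/2}\prod_i\phi_i(E_i/E_{i-1}).
\]
The sum is over filtrations of $E$ by subbundles, and $\fu$ is the nilradical of the filtration. Langlands' Plancherel formula \cite[VI.2]{MW2} states that, for $\Psi,\Psi'\in\mathcal D_n$,
\[
(\Psi,\Psi')=\sum_{\ell\ge1}\frac1{\ell!}\sum_{n_1+\dots+n_\ell=n}\int\Psi(\Eis)\,\overline{\Psi'(\Eis)}\ \prod_i\frac{d\pi_i}{\|\phi_i\|^2},
\]
where $\pi_i$ runs over the discrete spectrum of $\GL_{n_i}$. Residual representations are not generic \cite{MW1}, so $W_D$ kills $\Eis$ unless all $\phi_i$ are cuspidal. In that case \cite[Ch.~7]{Sha},
\[
|W_0(\Eis)|=q^{-(g-1)\sum_{i<j}n_in_j}\prod_i|W_0(\phi_i)|\ \prod_{i<j}|L(1,\pi_i\times\tilde\pi_j)|^{-1},
\]
where $1$ denotes the edge of the critical strip. Combining these formulas, we obtain
\begin{equation}\label{meas}
(W_D,W_{D'})=(q-1)\int s_D\,\overline{s_{D'}}\,d\varpi,\qquad
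d\varpi=\frac{q^{-(g-1)n^2}}{(q-1)\,\ell!}\cdot\frac{d\pi_1\cdots d\pi_\ell}{\cL^*},
\end{equation}
with $\cL^*=\lim_{u\to1}(1-u)^\ell\cL(u)$. By Lemma \ref{kuz}, $\varpi$ is a probability measure. Write $\varpi=\om+\om_e$, where $\om$ is the part with $\ell=1$.

The map $\pi\mapsto\xi_\pi$ is an $n$-fold dilation on each circle, and the dual of $\Pic X$ consists of $h$ circles. Fourier inversion on $\Pic X$ therefore gives, for smooth $G$,
\begin{equation}\label{inv}
\sum_{\pi\in\cF_n(\xi)}w_\pi G(\pi)=\sum_{M\in\Pic X}\xi(M)\int\xi_\pi(M)^{-1}G\,d\om .
\end{equation}
If $G\ge0$ is invariant under twisting, only the terms of degree zero survive, so
\begin{equation}\label{inv2}
\sum_{\pi\in\cF_n(\xi)}w_\pi G(\pi)\le h\int G\,d\om .
\end{equation}

\subsection{An upper bound for the number of cusp forms}

\begin{prop}\label{upper}
One has $\vol\cF_n\le(q-1)\,\kappa\beta\,q^{(g-1)n^2}\big(1+O(n^3q^{-(g-1)n})\big)$.
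\end{prop}

\begin{proof}
The volume is the mean over $d$ of the dimension of the space of cusp forms supported in degree $d$. By an argument familiar from Hall algebras, this dimension is at most the number of indecomposable bundles of degree $d$. Indeed, let $E$ be a bundle in the support of a cusp form $\phi$, with $\dim\End E$ minimal. Suppose $E=E'\oplus E''$ with both summands nonzero. The sum of $\phi$ over $\Ext^1(E'',E')$ is zero, while nonsplit extensions have smaller endomorphism algebras. This is a contradiction, so $E$ is indecomposable.

For an absolutely indecomposable $E$, the number of nilpotent endomorphisms is $\#\Aut E/(q-1)$. So the number of such $E$ is $q-1$ times the volume of the groupoid of pairs $(E,\vartheta)$, with $E$ absolutely indecomposable and $\vartheta$ nilpotent. Suppose $\vartheta^s=0\ne\vartheta^{s-1}$, and put $k_i=\rk\im\vartheta^{i-1}-\rk\im\vartheta^i$.

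We use two facts from Schiffmann's paper \cite[Prop.~3.1 and \S5]{Sch}.
\begin{itemize}
\item The groupoid of coherent sheaves of rank $\rho>0$ and given degree has volume $\kappa\beta q^{(g-1)\rho^2}$. For $\rho=0$, the volumes are the coefficients of $Z_\infty(t)$.
\item The groupoid of pairs with prescribed ranks and degrees of all $\im\vartheta^i$ has volume
\[
q^{(g-1)(\sum k_i^2-\sum\rho_i^2)}\prod_{i=1}^sv_i .
\]
Here $\rho_i=k_i-k_{i+1}$, and $v_i$ is the volume of the groupoid of sheaves of rank $\rho_i$ and a certain degree.
\end{itemize}
The last volume is therefore at most $C_0^sq^{(g-1)\sum k_i^2}$, with $C_0$ depending only on $g$. All $k_i\ge1$ for $i\le s$, so $\sum k_i^2\le n(n-s+1)$.

Consecutive slopes of an indecomposable bundle differ by at most $2g-2$. Each $\im\vartheta^i$ is both a subsheaf and a quotient of $E$. So there are at most $2gn^3$ possibilities for its rank and degree. The terms with $s\ge2$ thus contribute
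\[
\le\sum_{s\ge2}(2gn^3)^{s-1}C_0^s\,q^{(g-1)(n^2-(s-1)n)}\ll n^3q^{(g-1)(n^2-n)}.
\]
The term $s=1$ contributes at most $\kappa\beta q^{(g-1)n^2}$.

Any other indecomposable bundle is the direct image of an absolutely indecomposable bundle of rank $n/e$ over $\F_{q^e}$, for some $e\ge2$. The same estimates bound their number by $q^{(g-1)n^2/2+O(n\log n)}$.
\end{proof}

\subsection{The Whittaker period is almost cuspidal}

\begin{prop}\label{eis}
The total mass of $\om_e$ is $O(n^6q^{-N})$.
\end{prop}

\begin{proof}
We first claim that $\cL^*\gg(gn^2)^{-\ell}$. The series $\log\cL(u)$ has nonnegative coefficients, so $\cL(u_0)\ge1$ at $u_0=1-1/(gn^2)$. By \eqref{rh} we have $|\Theta'/\Theta|\le8gn^2$ on $[0,1]$. Hence
\[
|\Theta(1)|\gg|\Theta(u_0)|\ge|\Delta(u_0)|.
\]
Write $\Delta=(1-u)^\ell\Delta_0$. For $|\alpha|=1$ and $0<u<1$ one has
\begin{equation}\label{circ}
|1-u\alpha|\ge\sqrt u\,|1-\alpha| .
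\end{equation}
So $|\Delta(u_0)|\gg(gn^2)^{-\ell}|\Delta_0(1)|$. Since $\cL^*=\Theta(1)/\Delta_0(1)$, the claim follows.

By Proposition \ref{upper}, $\vol\cF_{n_i}\ll q^{(g-1)n_i^2}$. For $\ell\ge2$ we have $n^2-\sum n_i^2\ge\ell(n-1)$, and there are at most $n^\ell$ compositions. So by \eqref{meas} the mass is
\[
\ll\sum_{\ell\ge2}\frac1{\ell!}\big(Cn^3q^{-(g-1)(n-1)}\big)^\ell\ll n^6q^{-N}.\qedhere
\]
\end{proof}

\section{Harmonic moments}\label{s5}

\subsection{A Gaussian model}
Let $\mathcal R$ be the polynomial ring in variables $p_{x,e},\bar p_{x,e}$, $e\ge1$, both of weight $e\deg x$. We evaluate it on the spectrum by $p_{x,e}=\tr A_x^e$ and $\bar p_{x,e}=\tr A_x^{-e}$. Let $\E$ be the expectation for which the $p_{x,e}$ are independent centred complex Gaussians with $\E|p_{x,e}|^2=e$, as in \cite{DS}.

Koike's universal characters \cite{Ko} are defined at each point $x$ by
\[
\sum_{\la,\nu}s_\la(\mathbf a)s_\nu(\mathbf b)\,s_{[\la,\nu]}=\exp\sum_e\frac{p_e(\mathbf a)\,p_{x,e}+p_e(\mathbf b)\,\bar p_{x,e}-p_e(\mathbf a)p_e(\mathbf b)}e .
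\]
Their products over $x$ form a basis $s_{[\la,\nu]}$ of $\mathcal R$, compatible with the filtration by weight. For $|\la|+|\nu|\le n$ they evaluate to the functions \eqref{shin}. The generating function shows that $\E s_{[\la,\nu]}=0$ unless $\la$ and $\nu$ are empty. So Lemma \ref{kuz} gives
\begin{equation}\label{gauss}
\int T\,d\varpi=\E\,T\qquad\text{for all $T\in\mathcal R$ of weight at most $n/20$.}
\end{equation}

For $S\subset\{1,\dots,r\}$, let $\E_S$ be the expectation taken after the substitution
\[
p_{x,e}\mapsto p_{x,e}+\sum_{j\notin S}(\sqrt q\,z_j)^{-e\deg x},\qquad
\bar p_{x,e}\mapsto\bar p_{x,e}+\sum_{i\in S}(z_i/\sqrt q)^{e\deg x}.
\]
Write $s_\la(z)=\prod_xs_{\la(x)}(z_i^{\deg x})$. The generating function also gives
\begin{equation}\label{wick}
\E_S\,\overline{s_{[\la,\nu]}}=q^{-(|\la|+|\nu|)/2}\,s_\la(z_S)\,s_\nu(z_{S^c}^{-1}).
\end{equation}

\begin{prop}\label{twist}
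Let $n$ be large and let $T\in\mathcal R$ have weight at most $n/20$. Put $\delta(T)^2=\int|T|^2d\om_e$. Then, for $|z_i|=1$,
\[
\sum_{\pi\in\cF_n(\xi)}w_\pi T(\pi)\prod_iL(\pi,z_i)=\sum_S\ \prod_{j\notin S}\varepsilon z_j^N\prod_{i\in S,\,j\notin S}Z(z_i/z_j)\cdot\E_ST+O\big(n^C\delta(T)\big).
\]
\end{prop}

Theorem \ref{harm} is the case $T=1$, by Proposition \ref{eis}.

\subsection{Eisenstein series on $\GL_r$}
Let $\Eis_z$ be the Eisenstein series of the characters $M\mapsto z_i^{-\deg M}$. It converges for $|z_i/z_{i+1}|<1/q$. Put $\rho(t)=(t/q)^{g-1}/Z(t)$. The functional equation of $\zeta$ gives
\[
\mathsf c(t):=q^{1-g}\,\frac{\zeta(t)}{\zeta(t/q)}=\frac{\rho(t)}{\rho(1/t)}.
\]
We use three standard formulas; see \cite{Ha}, \cite[II.1--II.2]{MW2} and \cite[Ch.~7]{Sha}.

First, if $\bA$ is a chain of $r$ line bundles of mean degree $\bar d$, in which all maps are isomorphisms, then
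\begin{equation}\label{wh}
W(\bA)(\Eis_z)=(z_1\cdots z_r)^{-\bar d}\prod_{i<j}\rho(z_i/z_j).
\end{equation}
Let $\Wh(z)$ be this function for the chain $L_{1-r},\dots,L_0$.

Second, the constant term of type $(r',r'')$ is
\begin{equation}\label{ct}
\CT\Eis_z=\sum_{\#S=r'}\ \prod_{i<j,\ i\notin S,\ j\in S}\mathsf c(z_i/z_j)\cdot\Eis_{z_S}\otimes\Eis_{z_{S^c}}.
\end{equation}

Third, for a Laurent polynomial $f$, put $\sigma_f=\int f(z)\Eis_z\,dz$. The integral is over a compact torus in the domain of convergence, with its probability Haar measure. The function $\sigma_f$ has finite support, and
\[
\sum_F\frac{|\sigma_f(F)|^2}{\#\Aut F}=\Big(\frac h{q-1}\Big)^r\sum_{w\in S_r}\int f(z)\,\overline{f(1/\overline{wz})}\prod_{\text{inversions }i<j\text{ of }w}\mathsf c(z_i/z_j)\,dz .
\]

From now on we assume that $f$ is divisible by $\prod_{i<j}(1-qz_i/z_j)$. The only pole of $\mathsf c$ in the closed unit disc is $1/q$, and $|\mathsf c|=1$ on the unit circle. So we may move the contour to the unit torus, and we obtain
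\begin{equation}\label{l2}
\sum_F|\sigma_f(F)|^2/\#\Aut F\ll\|f\|_2^2 ,
\end{equation}
where $\|\cdot\|_2$ is the $L^2$-norm on the unit torus.

\subsection{Proof of Proposition \ref{twist}}\label{harmpf}
Put
\[
B=\sum_{F\text{ bounded}}\sigma_f(F)\,B_F/\#\Aut F .
\]
By Theorem \ref{orth} and \eqref{l2}, we have $(B,B)\ll\|f\|_2^2$.

Fix $M\in\Pic X$. Expand $T=\sum t_{\la\nu}\overline{s_{[\la,\nu]}}$ and put $W_T=\sum\bar t_{\la\nu}W_{M,\la,\nu}$. We compute $(B,W_T)$ in two ways.

\smallskip\noindent\emph{The spectral side.} Let $\phi$ be a cusp form. By \eqref{supp}, we may compute $B(\phi)$ by summing over all $F$. This is the Rankin--Selberg integral for $\GL_n\times\GL_r$ \cite[Lecture 5]{Co}. It unfolds to a sum over partitions $\la$ with at most $r$ terms.

Let $\bA_\la$ be the chain $L_{a-r}(-\la_a)$, $1\le a\le r$, and $A_\la$ the direct sum of its terms. The nilradical defining $W_{[\la,\emptyset]}$ is the sum of three parts: the nilradical defining $B_{A_\la}$, the one defining $W(\bA_\la)$, and $\cHom(L_1,A_\la)$. The last part has Euler characteristic $(g-1)r^2-|\la|$. Hence
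\[
B(\phi)=\sum_\la q^{((g-1)r^2-|\la|)/2}\;W_{[\la,\emptyset]}(\phi)\;W(\bA_\la)(\sigma_f).
\]
By \eqref{shin} and the Cauchy identity, this equals
\[
q^{(g-1)r^2/2}\,W_0(\phi)\int f(z)\Wh(z)\prod_iL(\pi,z_i)\,dz .
\]
So the cuspidal part of $(B,W_T)$ is
\begin{equation}\label{side}
(q-1)\,q^{(g-1)r^2/2}\int f(z)\Wh(z)\,I_M(z)\,dz,
\end{equation}
where $I_M(z)=\int\xi_\pi(M)^{-1}T(\pi)\prod_iL(\pi,z_i)\,d\om$. The non-cuspidal part of $W_T$ has squared norm $(q-1)\delta(T)^2$. By Cauchy--Schwarz, the rest of $(B,W_T)$ is $O(\|f\|_2\,\delta(T))$.

\smallskip\noindent\emph{The geometric side.} By Proposition \ref{bw}, $(B,W_T)=0$ unless $M\cong\Omega^{r''}$ with $0\le r''\le r$. In that case we insert \eqref{ct}, \eqref{wh} and \eqref{shin} into the formula of that proposition.

For empty $\la,\nu$, the chains $(L_{1-r},\dots,L_0)$, $\bA'$ and $\bA''$ have mean degrees
\[
(g-1)(r-1),\qquad (g-1)(r'-1),\qquad -(g-1)(2m+r''+1).
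\]
After division by $\Wh(z)$, each pair $i\in S$, $j\notin S$ contributes
\[
\rho(z_i/z_j)^{-1}=q^{g-1}(z_i/z_j)^{1-g}Z(z_i/z_j).
\]
Collecting powers, $z_i$ has exponent $0$ for $i\in S$, and $z_j$ has exponent $(2g-2)(m+r)=N$ for $j\notin S$. The power of $q^{g-1}$ is $\frac12(r'^2+r''^2)+r'r''=\frac12r^2$. General $\la,\nu$ contribute the additional factor \eqref{wick}; note that this factor vanishes if $\la$ or $\nu$ has too many terms. Thus $(B,W_T)$ is given by \eqref{side} with $I_M$ replaced by
\[
J_M(z)=\sum_{\#S=r'}\ \prod_{j\notin S}z_j^N\prod_{i\in S,\,j\notin S}Z(z_i/z_j)\cdot\E_ST .
\]
For all other $M$ we put $J_M=0$.

\smallskip\noindent\emph{Comparison.} We have shown that
\[
\int f\cdot\Wh\cdot(I_M-J_M)\,dz\ll\|f\|_2\,\delta(T).
\]
The function $\Wh$ is holomorphic for $|z_i/z_j|\le1$, $i<j$. In that region the only poles of $J_M$ are at $z_i/z_j=1/q$, and they are cancelled by $f$. So we may integrate over the unit torus. The allowed $f$ are dense in $L^2$, and $|\Wh(z)|\gg\prod_{i<j}|z_i-z_j|$ on the torus.

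It follows that the symmetric Laurent polynomial
\[
(I_M-J_M)\prod_{i\ne j}(1-qz_i/z_j)
\]
has $L^2$-norm $O(\delta(T))$ as a class function on $U(r)$. Its exponents are $O(n)$. Expanding it in irreducible characters and applying Cauchy--Schwarz, we get $I_M-J_M\ll n^C\delta(T)$ at every point of the torus.

Finally, integration along the circles of $\cF_n$ shows that $I_M=0$ unless $0\le\deg M\le r(2g-2)$. So the sum \eqref{inv} has $O(1)$ nonzero terms, and the proposition follows. \qed

\section{Removing the weights}\label{s6}

\subsection{}
Put $d=\lfloor n/200\rfloor$. Let $b\in\mathcal R$ be the coefficient of $u^d$ in
\[
\cL_\pi(u)=\exp\sum_{x,e}\frac{|p_{x,e}|^2}e(u/q)^{e\deg x}=\exp\sum_{l\ge1}t_l\,\frac{u^l}l,
\qquad t_l=q^{-l}\sum_{\deg x\mid l}\deg x\,|p_{x,l/\deg x}|^2 .
\]
It is nonnegative, invariant under twisting, and of weight $2d$. We will show that $b$ approximates $L^*_\pi$.

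We use Gaussian hypercontractivity \cite[Theorem 5.10]{Ja}: a polynomial $P$ of degree $k$ in Gaussian variables satisfies $\|P\|_j\le(j-1)^{k/2}\|P\|_2$ for $j\ge2$.

\begin{lem}\label{b}
One has $\E b^2\ll n^C$ and $\delta(b)\ll q^{-n/3}$. Moreover, uniformly when all $|z_i|$ are close to $1$,
\[
\E_Sb=\kappa\beta\prod_{i\in S,\,j\notin S}\ \prod_{l\ge2}\zeta(q^{-l}z_i/z_j)+O(q^{-d/3}).
\]
\end{lem}

\begin{proof}
For a Gaussian $p$ of variance $e$ and $|v|<1$, we have
\[
\E\exp\Big(\frac ve(p+\alpha)(\bar p+\alpha')\Big)=\frac1{1-v}\exp\frac{v\,\alpha\alpha'}{e(1-v)} .
\]
Taking $u=1-1/d$, this gives
\[
\E b^2\le u^{-2d}\,\E\cL_\pi(u)^2=u^{-2d}\prod_{x,e}\big(1-2(u/q)^{e\deg x}\big)^{-1}\ll n^C .
\]
By \eqref{gauss}, Proposition \ref{eis} and hypercontractivity,
\[
\delta(b)\ll(n^6q^{-N})^{1/4}(\E b^4)^{1/4}\ll n^Cq^{-n/2}\,3^d\ll q^{-n/3}.
\]
The same Gaussian integral gives
\[
\E_S\,\cL_\pi(u)=\prod_{e\ge1}\zeta\big((u/q)^e\big)\prod_{i\in S,\,j\notin S}\ \prod_{l\ge1}\zeta\big(u^lq^{-l-1}z_i/z_j\big).
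\]
In the disc $|u|\le q^{1/3}$ this function has a single pole, a simple one at $u=1$. Its residue gives the last formula.
\end{proof}

\begin{prop}\label{tv}
One has $\int|b-L^*_\pi|\,d\om\ll q^{-2cn}$ for some $c>0$.
\end{prop}

\begin{proof}
By \eqref{meas} and Proposition \ref{upper}, $\int L^*_\pi\,d\om\le\kappa\beta+O(n^3q^{-n})$. By \eqref{gauss} and Lemma \ref{b} with $r=0$, we have $\int b\,d\om=\kappa\beta+O(q^{-d/3})$. So it suffices to show that the integral of the positive part of $b-L^*_\pi$ is exponentially small.

By \eqref{rh},
\begin{equation}\label{tl}
|t_l-\tau\cdot\mathbf 1(\tau\mid l)|\le3gn^2q^{-l/2}.
\end{equation}
Call $\pi$ \emph{typical} if $|t_l-1|\le10^{-4}nq^{-l/3}$ for all $l\le13\log_qn$. Let $n$ be large and $\pi$ typical. Applying \eqref{tl} to the two largest such $l$, we see that $\tau=1$. Then \eqref{tl} extends the defining inequality to all $l$.

Consequently the function $(1-u)\cL_\pi(u)=\exp\sum(t_l-1)u^l/l$ is at most $\exp(3\cdot10^{-4}n)$ in absolute value on $|u|=q^{1/4}$. Its value at $1$ is $L_\pi^*$, and the sum of its coefficients up to degree $d$ is $b$. Cauchy's estimate gives $|b-L^*_\pi|\ll q^{-n/2000}$.

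It remains to treat the atypical $\pi$. The number of $x$ with $\deg x\mid l$ is $q^l/l+O(q^{l/2})$. Hence $\|t_l-1\|_2\ll lq^{-l/2}$ in the Gaussian model. Fix a small $\gamma>0$, and let $j$ be the largest even integer with $j\le\gamma n/l$. Then $(t_l-1)^j$ has weight at most $n/20$, and hypercontractivity gives $\|t_l-1\|_j\le10^{-4}nq^{-l/2}$.

By \eqref{gauss} and Markov's inequality, the $l$-th condition fails on a set of measure at most $q^{-lj/6}\ll n^5q^{-\gamma n/6}$. So the atypical set has exponentially small measure. The integral of $b$ over it is exponentially small too, by Cauchy--Schwarz and Lemma \ref{b}.
\end{proof}

\subsection{Proofs of Theorems \ref{count} and \ref{main}}
Let $c$ be as in Proposition \ref{tv}, decreased if necessary. The number
\[
v=w_\pi L^*_\pi=\kappa q^{-(g-1)(n^2-1)}/n
\]
does not depend on $\pi$. By \eqref{inv2},
\begin{equation}\label{tv2}
\sum_{\pi\in\cF_n(\xi)}|v-w_\pi b(\pi)|\ll q^{-2cn}.
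\end{equation}
Proposition \ref{twist} and Lemma \ref{b} give
\begin{equation}\label{bm}
\sum_{\pi\in\cF_n(\xi)}w_\pi b(\pi)\prod_iL(\pi,z_i)=\kappa\beta\,R_{Z_\infty}(z)+O(q^{-2cn}).
\end{equation}
Here the individual terms of the sum over $S$ have poles, so one more argument is needed. Replace $z_i$ by $z_iy^i$, and apply the maximum principle in $y$ on the annulus $\big||y|-1\big|\le1/N$. On its boundary, $z_j^N=O(1)$ and $Z(z_i/z_j)=O(N)$. So the error in Lemma \ref{b} is multiplied by at most $n^C$. The same argument shows that $R_Z$ and $R_{Z_\infty}$ are $O(n^C)$.

For $r=0$, formulas \eqref{tv2} and \eqref{bm} give Theorem \ref{count}.

Now let $r\ge1$ and put $\Lambda_\pi=\max_{|z|=1}|L(\pi,z)|$. We have
\[
\Lambda_\pi^{2k}\le(kN+1)\int_{|z|=1}|L(\pi,z)|^{2k}dz .
\]
So Theorem \ref{harm} shows that $\sum w_\pi\Lambda_\pi^{2k}$ is bounded by a power of $n$, for each fixed $k$. Take $k$ large. Cauchy--Schwarz, \eqref{inv2} and Lemma \ref{b} then give
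\[
\sum_{\pi\in\cF_n(\xi)\smallsetminus\cF_n^\flat(\xi)}w_\pi b(\pi)\,(1+\Lambda_\pi^r)\ll q^{-2cn}.
\]
With \eqref{tv2}, this shows that $\cF^\flat_n(\xi)$ omits a proportion $O(q^{-2cn})$ of the forms. It also shows that \eqref{bm} remains true when the sum is restricted to $\cF_n^\flat(\xi)$. On this subset, replacing $w_\pi b(\pi)$ by $v$ costs $O(q^{-2cn}q^{cn})$. This proves Theorem \ref{main}(ii).

For $q\ge10^9$, Proposition \ref{ld} below shows that the omitted proportion is at most $e^{-c'n^2}$. Since $\Lambda_\pi\le2^N$, part (i) follows. \qed

\begin{proof}[Proof of Corollary \ref{ks}]
We have $|L(\pi,1)|^{2k}=\varepsilon^{-k}L(\pi,1)^{2k}$. Take $r=2k$ and $z_i=e^{y_i/N}$ in \eqref{recipe}. After division by $N^{k^2}$, only the terms with $\#S=k$ survive in the limit. The convergence is uniform on compact sets away from the diagonals, hence everywhere by the maximum principle.

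Since $Z_\infty(t)\sim\kappa\beta/(1-t)$, the limit is $(\kappa\beta)^{k^2}$ times the corresponding limit for $Y(t)=1/(1-t)$. For this $Y$, the terms with $\#S=k$ add up, at $z_i=1$, to $\varepsilon^k$ times the $2k$-th absolute moment of the characteristic polynomial on $U(N)$ \cite{BG}. By \cite{KS}, that moment is asymptotic to $N^{k^2}\prod_{j<k}j!/(j+k)!$.
\end{proof}

\section{Appendix: Large deviations}\label{app}

\subsection{}
Lemma \ref{kuz} applies to polynomials of degree up to a constant times $n$ in \emph{each} Satake eigenvalue. This is more than \eqref{gauss} uses, and it gives estimates at speed $n^2$. In this section $l_0$ is a fixed integer, on which constants may depend, and sums over $(x,e)$ are restricted to $e\deg x\le l_0$.

\begin{lem}\label{tilt}
Let $y_{x,e}$ be complex numbers with $\sum2^e\deg x\,|y_{x,e}|\le(g-1)n/7$. Then, for large $n$,
\[
\int\exp\Big(2\re\sum y_{x,e}\,p_{x,e}/e\Big)\,d\om\le n^C\exp\sum|y_{x,e}|^2/e .
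\]
\end{lem}

\begin{proof}
Put $f_x(\alpha)=\exp\sum_ey_{x,e}\alpha^e/e$ and $a_x=\sum_e2^e|y_{x,e}|$. Then $|\log f_x|\le a_x$ for $|\alpha|\le2$. Let $\tilde f_x$ be the Taylor polynomial of $f_x$ of degree $d_x=\lceil3a_x+\log_2n\rceil$. By Cauchy's estimate, $|\tilde f_x/f_x-1|\le1/n$ on the unit circle.

The integrand is $|G|^2$, where $G=\prod_x\det f_x(A_x)$. Up to bounded factors it equals $|\tilde G|^2$, where $\tilde G=\prod_x\det\tilde f_x(A_x)$. Expand $|\tilde G|^2=\sum c_Ds_D$. Only sequences with $|D_a(x)|\le d_x$ occur, and for these
\[
\deg(D_1-D_n)\le2\sum d_x\deg x<(g-1)(n-1).
\]
By Lemma \ref{kuz}, only the constant sequences contribute to $\int|\tilde G|^2d\varpi$. There are at most $n^C$ of them.

For a constant sequence $|s_D|=1$. So $|c_D|$ is at most the mean of $|\tilde G|^2$ over $\prod_xU(n)$, which is bounded by a constant times the mean of $|G|^2$. By the Cauchy identity, the latter is at most $\exp\sum|y_{x,e}|^2/e$.
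\end{proof}

\begin{prop}\label{ld}
Let $q\ge10^9$ and $\epsilon>0$. There is $c'>0$ such that, for large $n$, the proportion of $\pi\in\cF_n(\xi)$ with $\Lambda_\pi>e^{\epsilon n}$ is at most $e^{-c'n^2}$.
\end{prop}

\begin{proof}
Let $\mathcal A\subset\cF_n$ be the set where $\Lambda_\pi>e^{\epsilon n}$. It is invariant under twisting. By Theorem \ref{count} and \eqref{inv2}, the proportion in question is
\[
\ll\int_{\mathcal A}L^*_\pi\,d\om\le\om(\mathcal A)^{1/2}\Big(\int(L^*_\pi)^2d\om\Big)^{1/2}.
\]
We show that $\om(\mathcal A)\le e^{-c''n^2}$ for some $c''>0$, and that the last integral is $e^{o(n^2)}$.

By \eqref{circ}, for $0<u<1$ and $|z|=1$,
\[
\log|L(\pi,z)|\le\tfrac N2\log\tfrac1u+\log|L(\pi,uz)|.
\]
The $l$-th coefficient of $\log L(\pi,z)$ is a linear combination of the $p_{x,e}$ with $e\deg x=l$, and its modulus is at most $N/l$. Choose $u$ close to $1$, then $l_0$ large, then $\epsilon'>0$ small. We find that every $\pi\in\mathcal A$ has $|p_{x,e}|\ge\epsilon'n$ for some $(x,e)$ with $e\deg x\le l_0$.

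Apply Lemma \ref{tilt} with a single nonzero $y_{x,e}\in\{\pm\gamma n,\pm i\gamma n\}$, where $\gamma<\epsilon'$ is small. Markov's inequality bounds the measure of this event by $4n^C\exp((\gamma^2-\gamma\epsilon')n^2/e)$. This proves the first assertion.

For the second, fix any $l_0$. By \eqref{rh} and \eqref{tl},
\[
\log L^*_\pi\le\sum q^{-e\deg x}|p_{x,e}|^2/e+12gn^2q^{-l_0/2}.
\]
Cover $\cF_n$ by at most $n^C$ sets, on each of which the $p_{x,e}$ with $e\deg x\le l_0$ vary by at most $1$. Given such a set, choose a point $\pi_0$ in it. Put $\vartheta_{x,e}=2q^{-e\deg x}$ and $y_{x,e}=\vartheta_{x,e}\,\bar p_{x,e}(\pi_0)$.

We check the hypothesis of Lemma \ref{tilt}. We have $\#X(\F_{q^l})\le gq^l$. By \eqref{tl}, also $t_l\le4gn^2q^{-l/2}$ for $l\le l_0$ and $n$ large. Cauchy--Schwarz then gives
\[
\sum2^e\deg x\,|y_{x,e}|\le\sum_{l\le l_0}2^{l+1}\sqrt{g\,t_l}\le4gn\sum_{l\ge1}(2q^{-1/4})^l\le\frac{(g-1)n}7 .
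\]
The last step is where we use $q\ge10^9$.

Since $2\vartheta-\vartheta^2\ge\vartheta$ for $0\le\vartheta\le1$, the lemma bounds the measure of our set by
\[
\exp\Big(-\sum\vartheta_{x,e}|p_{x,e}(\pi_0)|^2/e+O(n)\Big).
\]
On the same set, $(L_\pi^*)^2$ is at most $\exp\big(\sum\vartheta_{x,e}|p_{x,e}(\pi_0)|^2/e+24gn^2q^{-l_0/2}+O(n)\big)$. Therefore
\[
\int(L_\pi^*)^2d\om\le\exp\big(24gn^2q^{-l_0/2}+O(n)\big).
\]
As $l_0$ is arbitrary, this completes the proof.
\end{proof}

\begin{thebibliography}{CFKRS}
\bibitem[AK]{AK} J.~Andrade, J.~Keating, \emph{Conjectures for the integral moments and ratios of $L$-functions over function fields}, J. Number Theory \textbf{142} (2014).
\bibitem[BB]{BB} J.~Beineke, D.~Bump, \emph{Moments of the Riemann zeta function and Eisenstein series I}, J. Number Theory \textbf{105} (2004).
\bibitem[BDPW]{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen, C.~Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
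\bibitem[Bl]{Bl} V.~Blomer, \emph{Period integrals and Rankin--Selberg $L$-functions on $\GL(n)$}, Geom. Funct. Anal. \textbf{22} (2012).
\bibitem[BG]{BG} D.~Bump, A.~Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. \textbf{265} (2006).
\bibitem[Co]{Co} J.~Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, Fields Inst. Monogr. \textbf{20}, AMS, 2004.
\bibitem[CFKRS]{CFKRS} J.~B.~Conrey, D.~Farmer, J.~Keating, M.~Rubinstein, N.~Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005).
\bibitem[DS]{DS} P.~Diaconis, M.~Shahshahani, \emph{On the eigenvalues of random matrices}, J. Appl. Probab. \textbf{31A} (1994).
\bibitem[DGG]{DGG} A.~Diaconu, P.~Garrett, D.~Goldfeld, \emph{Moments for $L$-functions for $\GL_r\times\GL_{r-1}$}, in: Contributions in analytic and algebraic number theory, Springer, 2012.
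\bibitem[DJN]{DJN} J.~Dobrowolski, S.~Jana, R.~Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.
\bibitem[Dr]{Dr} V.~Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. \textbf{15} (1981).
\bibitem[Fl]{Fl} A.~Florea, \emph{The fourth moment of quadratic Dirichlet $L$-functions over function fields}, Geom. Funct. Anal. \textbf{27} (2017).
\bibitem[GRS]{GRS} D.~Ginzburg, S.~Rallis, D.~Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[Ha]{Ha} G.~Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. \textbf{100} (1974).
\bibitem[JS]{JS} H.~Jacquet, J.~Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981).
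\bibitem[JN]{JN} S.~Jana, R.~Nunes, \emph{Moments of $L$-functions via a relative trace formula}, arXiv:2309.06461.
\bibitem[Ja]{Ja} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge Univ. Press, 1997.
\bibitem[KaS]{KaS} N.~Katz, P.~Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS, 1999.
\bibitem[KS]{KS} J.~Keating, N.~Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. \textbf{214} (2000).
\bibitem[Ko]{Ko} K.~Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. \textbf{74} (1989).
\bibitem[KM]{KM} E.~Kowalski, P.~Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. \textbf{100} (1999).
\bibitem[La]{La} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).
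\bibitem[MPPR]{MPPR} J.~Miller, P.~Patzt, D.~Petersen, O.~Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
\bibitem[MW1]{MW1} C.~M{\oe}glin, J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{22} (1989).
\bibitem[MW2]{MW2} C.~M{\oe}glin, J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Sa]{Sa} W.~Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory \textbf{14} (2020).
\bibitem[Sch]{Sch} O.~Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. \textbf{183} (2016).
\bibitem[Sha]{Sha} F.~Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, AMS, 2010.
\bibitem[Shi]{Shi} T.~Shintani, \emph{On an explicit formula for class-$1$ ``Whittaker functions'' on $\GL_n$ over $\mathfrak P$-adic fields}, Proc. Japan Acad. \textbf{52} (1976).
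\bibitem[Yu]{Yu} H.~Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. \textbf{197} (2023).
\end{thebibliography}

\end{document}
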